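# Arhangel'skii's problem on Lindelöf spaces with points $G_\delta$, and products of Lindelöf spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** After a measurable cardinal is Lévy collapsed to $\omega_2$, every Lindelöf Hausdorff space with points $G_\delta$ has cardinality at most $\mathfrak c=2^{\aleph_0}$. Together with Shelah's consistent counterexample, this shows that Arhangel'skii's problem is independent of ZFC, relative to a measurable cardinal. After a supercompact cardinal is collapsed, every regular productively Lindelöf space has Lindelöf countable power, which gives a consistent positive answer to a problem of Michael. We also construct in ZFC a regular Lindelöf space whose square has a closed discrete subset of size $2^{\mathfrak c}$, and we show that $2^{\mathfrak c}$ is consistently optimal. This answers two questions of Usuba.

## 1. Introduction

Write $L(X)$ for the Lindelöf degree of $X$ and $e(X)$ for its extent, the supremum of the sizes of its closed discrete subsets.

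### Points $G_\delta$

Arhangel'skii [2] proved in 1969 that first countable Lindelöf Hausdorff spaces have size at most $\mathfrak c$. He asked whether it suffices that every point be a $G_\delta$, and showed that such spaces are smaller than the first measurable cardinal. Juhász [10] constructed large $T_1$ examples, so the Hausdorff assumption matters.

Shelah [14] forced a zero-dimensional counterexample of size $\aleph_2=\mathfrak c^+$, and Gorelic [8] forced one of size $2^{\aleph_1}$. Dow [6] obtained one from $\diamondsuit^*$, and Usuba [17] from $\mathrm{CH}+\square(\omega_2)$. By the last result, a positive answer together with CH requires at least the consistency of a weakly compact cardinal.

The consistency of a positive answer has remained open; see [16, §4]. Tall [15] obtained it from a supercompact cardinal for *indestructible* spaces, those which stay Lindelöf after countably closed forcing. Scheepers [13] reduced the hypothesis to a measurable cardinal. Dow's example shows that indestructibility can fail. We remove that restriction.

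**Theorem A.** *If $\kappa$ is measurable, then $\mathrm{Col}(\omega_1,{<}\kappa)$ forces that every Lindelöf Hausdorff space with points $G_\delta$ has cardinality at most $\aleph_1=\mathfrak c$.*

If GCH holds in the ground model, it also holds in this extension.

### Countable powers

A space is *productively Lindelöf* if its product with every Lindelöf space is Lindelöf. Michael asked whether the countable power of a regular productively Lindelöf space is Lindelöf; see [16, §1]. Under CH this was known for spaces of weight at most $\aleph_1$ (Alster [1]), for spaces with $L(X^\omega)\le\aleph_1$ (Burton and Tall [4]), and for countably tight spaces (Medini and Zdomskyy [12]).

**Theorem B.** *If $\kappa$ is supercompact, then $\mathrm{Col}(\omega_1,{<}\kappa)$ forces the following.*

1. *If $X^2$ is Lindelöf, then $L(X^\omega)\le\aleph_1$.*
2. *If $X$ is regular and productively Lindelöf, then $X^\omega$ is Lindelöf.*

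### Finite products

Another old problem asks whether $L(X\times Y)\le\mathfrak c$ for all Lindelöf $X,Y$; see [16, §7] and [19]. Shelah [14], Gorelic [9] and Usuba [18, 19] gave consistent counterexamples, but none was known in ZFC. The best known upper bound was the least $\omega_1$-strongly compact cardinal (Bagaria and Magidor [3]).

Usuba [18] showed that, after adding a Cohen real, this cardinal is the supremum of the (weak) Lindelöf degrees of squares of Lindelöf spaces, and the least measurable cardinal is the supremum of their extents. He asked whether these two statements are theorems of ZFC.

**Theorem C (ZFC).** *There is a zero-dimensional Lindelöf Hausdorff space $X$ such that $X^2$ has a closed discrete subset of size $2^{\mathfrak c}$.*

**Theorem D.** *If there are two supercompact cardinals, then in some forcing extension $L(X\times Y\times Z)\le\aleph_2=2^{\mathfrak c}$ for all Lindelöf spaces $X,Y,Z$.*

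Thus, relative to large cardinals, Theorem C is optimal and both of Usuba's questions have negative answers.

### Method

As in [18], we study covers of spaces of ultrafilters by $G_\delta$-sets. Theorems A and B follow from one covering theorem, Theorem 4.1. Its proof never requires a space to stay Lindelöf in a forcing extension. A generic embedding is used to find a Cantor scheme in the ground model, and compactness of $2^\omega$ turns this scheme into a countably complete filter. Section 5, which proves Theorem C, can be read independently.

## 2. Preliminaries

Filters are proper. No separation axioms are assumed unless stated, and "regular" includes Hausdorff. For distinct functions $x,y$ on the same ordinal, $\Delta(x,y)$ is the first place where they differ.

Let $\beta D$ be the space of ultrafilters on a set $D$. For a filter $F$ on $D$, put $[F]=\{u\in\beta D:F\subseteq u\}$. A set $S\subseteq D$ is *$F$-positive* if $D\setminus S\notin F$.

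A *tower* is a decreasing sequence $T=(T_k)_{k<\omega}$ of subsets of $D$. Put
$$[T]=\{u\in\beta D:T_k\in u\text{ for all }k\}.$$
A subset of $\beta D$ is *$G_\delta$-open* if it is a union of sets $[T]$. The termwise union of two towers satisfies $[T^0\cup T^1]=[T^0]\cup[T^1]$.

For a map $f$ from $D$ to a space, let $O(f)$ be the set of $u\in\beta D$ along which $f$ has no limit.

**Lemma 2.1.** *If $X$ is Lindelöf and $f:D\to X$, then $O(f)$ is $G_\delta$-open, and $[\mathcal G]\not\subseteq O(f)$ for every $\sigma$-complete filter $\mathcal G$ on $D$.*

*Proof.* If $u\in O(f)$, then $X$ is covered by open sets $V$ with $f^{-1}[V]\notin u$. Take a countable subcover $\{V_n:n<\omega\}$ and put $T_k=D\setminus\bigcup_{n\le k}f^{-1}[V_n]$. Then $u\in[T]\subseteq O(f)$.

The closed sets $\overline{f[S]}$, $S\in\mathcal G$, have the countable intersection property, so they have a common point $x$. Extend $\mathcal G$ to an ultrafilter containing the preimages of all neighbourhoods of $x$. ∎

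### Generic embeddings

In a poset, smaller conditions are stronger and *open* means downward closed. A poset is *$\omega_2$-closed* if all decreasing sequences of length less than $\omega_2$ have lower bounds. We use the following standard hypothesis (compare [11]).

> $\mathrm{GS}(\lambda)$: There is a $\sigma$-closed poset $R$ such that every $R$-generic extension $V[K]$ has an elementary embedding $j:V\to N\subseteq V[K]$, with $N$ transitive, $\mathrm{crit}(j)=\omega_2^V$, $j(\omega_2^V)>\lambda$ and $j''\lambda\in N$.

Such an embedding has the following properties.

* **(J1)** If $|Z|\le\aleph_1$ in $V$, then $j(Z)=j''Z$. Also, $j$ fixes every real.
* **(J2)** If $|Z|\le\lambda$ in $V$, then $j''Z$ belongs to $N$ and has size at most $\aleph_1$ there.
* **(J3)** Every $\omega$-sequence $(x_n)\in V[K]$ of elements of $V$ belongs to $V$, and $j((x_n))=(j(x_n))$.

The next two lemmas are standard; see [5] and [7].

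**Lemma 2.2.** *If $\kappa$ is measurable, then $\mathrm{Col}(\omega_1,{<}\kappa)$ forces CH, $2^{\aleph_1}=\aleph_2$ and $\mathrm{GS}(\aleph_2)$. If $\kappa$ is supercompact, it also forces $\mathrm{GS}(\lambda)$ for all $\lambda$.*

*Proof.* The cardinal arithmetic holds because $\kappa$ is inaccessible. Let $j$ witness that $\kappa$ is $\lambda$-supercompact, with $\lambda=\kappa$ in the measurable case. Then
$$j(\mathrm{Col}(\omega_1,{<}\kappa))\cong\mathrm{Col}(\omega_1,{<}\kappa)\times R,\qquad R=\mathrm{Col}(\omega_1,[\kappa,j(\kappa))).$$
The poset $R$ remains $\sigma$-closed after the first collapse, and forcing with it lifts $j$. ∎

**Definition.** A *deciding system* over a filter $F$ on $D$ consists of a $\sigma$-closed poset $Q$ and $\sigma$-complete filters $F_q\supseteq F$ on $D$, for $q\in Q$, such that:

* if $q'\le q$, then $F_q\subseteq F_{q'}$;
* if $S$ is $F_q$-positive, then $S\in F_{q'}$ for some $q'\le q$.

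**Lemma 2.3.** *Under $\mathrm{GS}(\lambda)$, there is a deciding system over every $\omega_2$-complete filter with a base of size at most $\lambda$.*

*Proof.* Let $\mathcal B$ be such a base. By (J2) and elementarity, $\bigcap j''\mathcal B\neq\emptyset$. Let $\dot d$ be a name for an element of this intersection. Put $Q=R$ and $F_q=\{S\subseteq D:q\Vdash\dot d\in j(S)\}$. ∎

## 3. Cantor schemes

Throughout this section assume CH, and fix a deciding system $(F_q)_{q\in Q}$ over a filter $F$ on $D$. Fix a regular $\theta>\omega_2$ such that $H_\theta$ contains the system, $\mathcal P(D)$ and $\mathcal P(Q\times Q)$.

A *good model* is an $M\prec H_\theta$ of size $\aleph_1$ that contains the system and is closed under $\omega$-sequences. By CH, every subset of $H_\theta$ of size at most $\aleph_1$ is contained in a good model. If $M$ is good, then $Q\cap M$ is $\sigma$-closed.

For $r\in Q\cap M$, call $S\subseteq D$ *$M$-dense below $r$* if $S$ is $F_q$-positive for every $q\le r$ in $Q\cap M$. The set $S$ need not belong to $M$. This property is preserved by enlarging $S$ and by strengthening $r$ within $M$.

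A *scheme* in a poset is a family $\vec r=(r_s)_{s\in2^{<\omega}}$ with $r_t\le r_s$ whenever $s\subseteq t$. For $g\in2^\omega$ put
$$g^{[k]}=(g\restriction k)^\frown(1-g(k)).$$
Thus $\Delta(g,h)=k$ exactly when $h$ extends $g^{[k]}$.

Let $\vec r\in M$ be a scheme in $Q$. A tower $T$ *surrounds $g$ over $(M,\vec r)$* if $T_k$ is $M$-dense below $r_{g^{[k]}}$ for every $k$.

### From schemes to filters

**Lemma 3.1.** *For $\alpha<\omega_1$, let $M_\alpha$ be a good model containing the scheme $\vec r$, and let $T^\alpha$ surround $g_\alpha\in 2^\omega$ over $(M_\alpha,\vec r)$. Suppose that $M_\beta\cup\{T^\beta\}\subseteq M_\alpha$ whenever $\beta<\alpha$. Then there is a $\sigma$-complete filter $\mathcal G\supseteq F$ such that for every $u\in[\mathcal G]$ there is $g\in2^\omega$ with*
$$u\in[T^\alpha]\quad\text{for all }\alpha\text{ such that }g_\alpha=g.$$

*Proof.* For $\delta<\omega_1$ choose $h_\delta\in2^\omega\setminus\{g_\alpha:\alpha<\delta\}$. We first find $q^\delta\in Q$ such that
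$$T^\alpha_{\Delta(g_\alpha,h_\delta)}\in F_{q^\delta}\quad\text{for all }\alpha<\delta.\tag{1}$$

Construct a decreasing sequence $q_\alpha\in Q\cap M_\alpha$, for $\alpha\le\delta$. Let $q_0\in M_0$ be a lower bound of $\{r_{h_\delta\restriction n}:n<\omega\}$. Given $q_\alpha$ with $\alpha<\delta$, put $k=\Delta(g_\alpha,h_\delta)$. Since $q_\alpha\in M_\alpha$ and $q_\alpha\le r_{g_\alpha^{[k]}}$, the set $T^\alpha_k$ is $F_{q_\alpha}$-positive. By elementarity of $M_{\alpha+1}$, it contains some $q_{\alpha+1}\le q_\alpha$ with $T^\alpha_k\in F_{q_{\alpha+1}}$. At a limit $\alpha$, use the $\sigma$-closure of $Q\cap M_\alpha$. The last condition of the sequence is the required $q^\delta$.

Now put
$$\mathcal G=\{S\subseteq D:S\in F_{q^\delta}\text{ for all but countably many }\delta<\omega_1\}.$$
This is a $\sigma$-complete filter extending $F$.

Suppose the conclusion fails for some $u\in[\mathcal G]$. For each $g\in2^\omega$ choose $\alpha(g)$ and $k(g)$ with $g_{\alpha(g)}=g$ and $T^{\alpha(g)}_{k(g)}\notin u$. By compactness there is a finite $Z\subseteq2^\omega$ such that every element of $2^\omega$ extends $g\restriction k(g)$ for some $g\in Z$.

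Let $\delta>\max_{g\in Z}\alpha(g)$. Some $g\in Z$ satisfies $\Delta(g,h_\delta)\ge k(g)$, and then $T^{\alpha(g)}_{k(g)}\in F_{q^\delta}$ by (1). Hence
$$\bigcup_{g\in Z}T^{\alpha(g)}_{k(g)}\in\mathcal G\subseteq u.$$
This is impossible, since none of these finitely many sets belongs to $u$. ∎

The rest of this section produces surrounding towers.

**Lemma 3.2.** *Let $M$ be good. Let $\mathcal W$ be a nonempty family of nonempty open subsets of $Q\cap M$, directed downwards under inclusion. There is a filter $\mathcal E\supseteq F$ on $D$ such that, for every $\mathcal E$-positive $S$ and every $W\in\mathcal W$, the set $S$ is $M$-dense below some element of $W$. If $\mathcal W$ is countably directed, then $\mathcal E$ is $\sigma$-complete.*

*Proof.* Put $S\in\mathcal E$ if, for some $W\in\mathcal W$, the open set $\{q\in W:S\in F_q\}$ is dense in $W$. Any smaller member of $\mathcal W$ is then also a witness, so $\mathcal E$ is a filter extending $F$. In a $\sigma$-closed poset, countable intersections of dense open sets are dense. This gives the last assertion.

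Let $S$ be $\mathcal E$-positive and $W\in\mathcal W$. Since $D\setminus S\notin\mathcal E$, there is $r\in W$ such that $D\setminus S\notin F_q$ for all $q\le r$ in $Q\cap M$. ∎

### Directions

Let $P\in V$ be a poset, and write $P_q=\{r\in P:r\le q\}$. Let $\mathcal A$ be the family of open subsets of $P\times P$ that belong to $V$. For $A\in\mathcal A$, let $A^\perp\in\mathcal A$ be the set of pairs with no extension in $A$. The set $A\cup A^\perp$ is dense.

Work in an extension of $V$ containing a $V$-generic filter $H\subseteq P$. A *direction at $H$* is a family $w\subseteq\mathcal A\setminus\{\emptyset\}$ such that:

* $w$ is closed under finite intersections;
* $P_q\times P_q\in w$ for every $q\in H$;
* for every $A\in\mathcal A$, either $A\in w$ or $A^\perp\in w$.

Any subfamily of $\mathcal A\setminus\{\emptyset\}$ that is maximal with the first two properties is a direction. Indeed, if $A\notin w$, then $A$ is disjoint from some $B\in w$. Thus $B\subseteq A^\perp$, and maximality gives $A^\perp\in w$.

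For $A\in w$ and $e<2$ put
$$W^e(A)=\{q_{1-e}:(q_0,q_1)\in A,\ q_e\in H\}.$$
This is an open subset of $P$, and it is monotone in $A$. It is also nonempty. To see this, note that the projection of $A$ to coordinate $e$ is an open set in $V$. Every $q\in H$ has an extension in it, since $A$ meets $P_q\times P_q$. By genericity, $H$ meets this projection.

The following lemma is the key step.

**Lemma 3.3.** *Let $R$ be a poset. Suppose that $p^*\in R$ forces that $\dot H\subseteq P$ is $V$-generic, that $\dot w$ is a direction at $\dot H$, and that, for all $e<2$ and $k<\omega$, the set $\dot U^e_k$ is an open subset of $P$ meeting $W^e(A)$ for every $A\in\dot w$.*

*Then in $V$ there are schemes $(p_s)$ in $R$ and $(r_s)$ in $P$ such that $p_\emptyset=p^*$ and*
$$p_{s^\frown e}\Vdash r_{s^\frown(1-e)}\in\dot U^e_{|s|}\qquad(s\in2^{<\omega},\ e<2).$$

*Proof.* For $p\le p^*$, call $q\in P$ a *reduct* of $p$ if, for every $q'\le q$, some extension of $p$ forces $q'\in\dot H$. The reducts of $p$ form an open set. Its union with $\{q:p\Vdash q\notin\dot H\}$ is dense. Hence $p$ forces that $\dot H$ contains a reduct of $p$.

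We construct the schemes so that $r_s$ is a reduct of $p_s$. Let $r_\emptyset$ be any reduct of $p^*$. Given $p=p_s$ and $r=r_s$, put $k=|s|$. For $e<2$ define in $V$
$$A_e=\{(q_0,q_1):\text{ for some }p'\le p,\ \ q_e\text{ is a reduct of }p'\text{ and }p'\Vdash q_{1-e}\in\dot U^e_k\}.$$
Both sets belong to $\mathcal A$. Since $r$ is a reduct of $p$, we may pass to a generic extension $V[K]$ with $p\in K$ and $r\in H$.

We claim that $A_e\in w$. Otherwise $A_e^\perp\in w$, so there is $(q_0,q_1)\in A_e^\perp$ with $q_e\in H$ and $q_{1-e}\in U^e_k$. Choose $p'\le p$ in $K$ forcing the latter statement. The filter $H$ contains a reduct of $p'$, and therefore contains one below $q_e$. Replacing $q_e$ by this reduct gives an extension of $(q_0,q_1)$ in $A_e$, a contradiction.

Consequently $A_0\cap A_1\cap(P_r\times P_r)$ belongs to $w$, so this ground model set is nonempty. Back in $V$, choose $(r_{s^\frown0},r_{s^\frown1})$ in it, and let $p_{s^\frown e}$ witness membership in $A_e$. ∎

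### Using a generic embedding

Let $\Lambda$ be either a good model or $H_\theta$ itself, and put $P=Q\cap\Lambda$. Let $\lambda=2^{\aleph_1}$ in the first case and $\lambda=|H_\theta|$ in the second. Suppose that $R$ witnesses $\mathrm{GS}(\lambda)$, and consider $j:V\to N\subseteq V[K]$. Inside $N$, our terminology refers to $j(H_\theta)$ and to the image of the deciding system.

By elementarity, (J2) and (J3), the model
$$M^*=j''\Lambda$$
is good in $N$, and $j(Q)\cap M^*=j''P$.

The isomorphism $j:P\to j''P$ carries each ground model set $A\subseteq P$ to $j''A=j(A)\cap j''P$, and similarly for subsets of $P\times P$. Thus, by (J2), $N$ contains the copy of $\mathcal A$ and the copy of the family of ground model dense subsets of $P$. Both have size at most $\aleph_1$ in $N$.

Call $(H,w)$ *admissible* if $H\subseteq P$ is $V$-generic, $w$ is a direction at $H$, and the copies $j''H$ and $\{j''A:A\in w\}$ belong to $N$.

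Admissible pairs exist. In $N$, use the $\sigma$-closure of $j''P$ to build a decreasing $\omega_1$-sequence meeting all the copied dense sets. It generates the copy of a $V$-generic filter $H$. Zorn's lemma in $N$ then gives the copy of a direction at $H$.

For an admissible pair and $e<2$, apply Lemma 3.2 in $N$ to $M^*$ and $\{j''W^e(A):A\in w\}$. Denote the resulting filter on $j(D)$ by $\mathcal E^e$. It extends $j(F)$.

**Lemma 3.4.** *Suppose that $p^*\in R$ forces that $(\dot H,\dot w)$ is admissible, that $\dot T^0,\dot T^1\in N$ are towers on $j(D)$, and that $[\dot T^e]\cap[\dot{\mathcal E}^e]\ne\emptyset$ in $N$ for both $e<2$.*

*Then there is a scheme $\vec r\in\Lambda$ in $P$ such that, for every $g\in2^\omega$, some $p_g\le p^*$ forces*
$$N\models\ \dot T^0\cup\dot T^1\text{ surrounds }g\text{ over }(M^*,j(\vec r)).$$

*Proof.* Let $\dot U^e_k$ name the set of $r\in P$ such that, in $N$, $T^e_k$ is $M^*$-dense below $j(r)$. Each $T^e_k$ is $\mathcal E^e$-positive, so by Lemma 3.2 these names satisfy the hypothesis of Lemma 3.3. Take the resulting schemes $(p_s)$ and $\vec r$. By countable closure, $\vec r\in\Lambda$.

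Let $p_g$ be a lower bound of $\{p_{g\restriction k}:k<\omega\}$. For every $k$, it forces that $T^{g(k)}_k$ is $M^*$-dense below $j(r_{g^{[k]}})$. The same is then forced for the larger set $T^0_k\cup T^1_k$. ∎

## 4. The covering theorem and Theorems A and B

**Theorem 4.1.** *Assume CH and $\mathrm{GS}(2^{\aleph_1})$. Suppose there is a deciding system over a filter $F$ on $D$. Let $(O_i)_{i\in I}$ be $G_\delta$-open subsets of $\beta D$ that cover $[F]$. Then there are a $\sigma$-complete filter $\mathcal G\supseteq F$ and a set $a\subseteq I$ with $|a|\le2$ such that every $u\in[\mathcal G]$ satisfies one of the following:*

* *$u\in O_i$ for some $i\in a$;*
* *$u\in O_i$ for uncountably many $i\in I$.*

*Proof.* Use the setting of Section 3, with $\theta$ so large that $I\in H_\theta$.

**Claim.** *Every good $M$ contains a scheme $\vec r$ in $Q$ and a set $a\subseteq I$ with $|a|\le2$ that have the following property. For every $g\in2^\omega$ there are $i_0,i_1\in a\cup(I\setminus M)$ and a tower $T$ that surrounds $g$ over $(M,\vec r)$ and satisfies $[T]\subseteq O_{i_0}\cup O_{i_1}$.*

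To prove this, take $\Lambda=M$. Then $M^*=j(M)$ by (J1). Write $(O^*_i)_{i\in j(I)}$ for the image of the cover under $j$, and choose an admissible pair.

Since $\mathcal E^e\supseteq j(F)$, in $N$ there are, for each $e<2$, an index $i_e\in j(I)$ and a tower $T^e$ with
$$[T^e]\cap[\mathcal E^e]\neq\emptyset,\qquad[T^e]\subseteq O^*_{i_e}.$$
Let $a=\{i\in I\cap M:j(i)\in\{i_0,i_1\}\}$. Then $a\in M$ and $|a|\le2$. Because $j(M)=j''M$, we have $i_0,i_1\in j(a\cup(I\setminus M))$.

Choose names for these objects and a condition $p^*$ forcing all of the above, with this value of $a$. Lemma 3.4 gives a scheme $\vec r\in M$. For each $g$, the condition $p_g$ forces that $i_0$, $i_1$ and $T^0\cup T^1$ witness in $N$ the $j$-image of the required statement about $g$. Elementarity proves the claim.

For every good $M$, fix a pair $z_M=(\vec r,a)\in M$ as in the claim. There is a single $z$ such that every subset of $H_\theta$ of size at most $\aleph_1$ is contained in a good $M$ with $z_M=z$. Otherwise, choose a counterexample $Y_z$ for each $z\in H_\theta$. The union of a suitable increasing $\omega_1$-chain of good models is a good $M$ with $Y_z\subseteq M$ for all $z\in M$. Taking $z=z_M$ gives a contradiction.

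Fix such a $z=(\vec r,a)$. By CH, list $2^\omega$ as $(g_\alpha)_{\alpha<\omega_1}$, with each element occurring uncountably often. Recursively choose good models $M_\alpha$ with $z_{M_\alpha}=z$, and witnesses $T^\alpha,i_0^\alpha,i_1^\alpha$ to the claim for $M_\alpha$ and $g_\alpha$, so that
$$M_\beta\cup\{T^\beta,i_0^\beta,i_1^\beta\}\subseteq M_\alpha\qquad(\beta<\alpha).$$

Let $\mathcal G$ be given by Lemma 3.1, and let $u\in[\mathcal G]\setminus\bigcup_{i\in a}O_i$. For uncountably many $\alpha$ we have $u\in[T^\alpha]\subseteq O_{i_0^\alpha}\cup O_{i_1^\alpha}$. For each such $\alpha$, therefore, $u\in O_i$ for some $i\in M_{\alpha+1}\setminus M_\alpha$. These indices are pairwise distinct. ∎

### Proof of Theorem A

By Lemma 2.2, it suffices to work under CH and $\mathrm{GS}(2^{\aleph_1})$. Suppose that $X$ is a Lindelöf Hausdorff space with points $G_\delta$, and that $D\subseteq X$ has size $\aleph_2$. Let
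$$F=\{S\subseteq D:|D\setminus S|\le\aleph_1\}.$$
This filter is $\omega_2$-complete and has a base of size $\aleph_2$. By Lemma 2.3 there is a deciding system over it.

Fix $x\in X$. The subspace $X\setminus\{x\}$ is an $F_\sigma$, hence Lindelöf. Since $X$ is Hausdorff, this subspace is covered by countably many open sets, each disjoint from some neighbourhood of $x$. So there are decreasing open neighbourhoods $U_k(x)$ of $x$ with
$$\bigcap_{k<\omega}\overline{U_k(x)}=\{x\}.$$
Put
$$O_x=\{u\in\beta D:U_k(x)\cap D\in u\text{ for all }k\}.$$
Let $O_\infty$ be the set of ultrafilters on $D$ with no limit in $X$. It is $G_\delta$-open by Lemma 2.1.

An ultrafilter converging to $y\in X$ belongs to $O_y$. If it belongs to $O_x$, then $y\in\bigcap_k\overline{U_k(x)}$, so $x=y$. Thus $(O_i)_{i\in X\cup\{\infty\}}$ covers $\beta D$, and an ultrafilter converging to $y$ belongs to $O_i$ only for $i=y$.

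Take $\mathcal G$ and $a$ from Theorem 4.1. As $a$ is finite, $X\setminus a$ is an $F_\sigma$ in $X$, hence Lindelöf, and $D\setminus a\in\mathcal G$. Apply Lemma 2.1 to the inclusion $D\setminus a\to X\setminus a$. It gives $u\in[\mathcal G]$ converging to a point $y\notin a$. This $u$ satisfies neither alternative of Theorem 4.1, a contradiction. ∎

### Proof of Theorem B

By Lemma 2.2, we may assume CH and $\mathrm{GS}(\lambda)$ for all $\lambda$.

(1) Suppose that $X^2$ is Lindelöf and that some open cover of $D=X^\omega$ has no subcover of size at most $\aleph_1$. The complements of its members lie in an $\omega_2$-complete filter $F$, and no member of $[F]$ converges. Hence
$$[F]\subseteq\bigcup_{n<\omega}O(\pi_n),$$
where $\pi_n$ is the $n$th projection.

By Lemmas 2.1 and 2.3, Theorem 4.1 applies. Its second alternative is impossible for a countable index set. So there are $m,n<\omega$ and a $\sigma$-complete filter $\mathcal G$ with $[\mathcal G]\subseteq O(\pi_m)\cup O(\pi_n)$. This contradicts Lemma 2.1 for $(\pi_m,\pi_n):D\to X^2$.

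(2) This follows from (1) and the result of [4] quoted in the introduction. For completeness, we derive it from Alster's theorem [1]: *under CH, a regular productively Lindelöf space of weight at most $\aleph_1$ has Lindelöf countable power.*

The space $X$ is Tychonoff and $X^2$ is Lindelöf. By (1), it suffices to consider a cover $\mathcal U$ of $X^\omega$ by at most $\aleph_1$ basic open boxes whose sides are cozero sets. The functions defining these cozero sets give a continuous surjection $f:X\to Y\subseteq[0,1]^{\omega_1}$. The cover $\mathcal U$ is the preimage under $f^\omega$ of an open cover of $Y^\omega$. As a continuous image of $X$, the space $Y$ is productively Lindelöf. So $Y^\omega$ is Lindelöf, and $\mathcal U$ has a countable subcover. ∎

## 5. Proof of Theorem C

We work in ZFC. Let $D$ be the set of functions from $\mathfrak c$ to $2$, with the discrete topology. We construct Lindelöf subspaces $X_0,X_1\subseteq\beta D$ with $X_0\cap X_1=D$. Then $\{(x,x):x\in D\}$ is closed and discrete in $X_0\times X_1$, so the topological sum $X_0\oplus X_1$ proves the theorem.

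As in the constructions of Dow [6] and Usuba [17, 19], we label by reals the cones that split off a branch. We also record the side on which each cone splits off, and use complementary Bernstein sets on the two sides.

### The spaces

Fix an injection $c:\mathfrak c\to2^\omega$. Fix a partition $2^\omega=B_0\cup B_1$ such that neither part contains an uncountable compact set. Partition $C=2^\omega\times2$ into
$$C_i=(B_i\times\{0\})\cup(B_{1-i}\times\{1\})\qquad(i<2).$$
Compact subsets of $C_i$ are countable. For every $\rho\in2^\omega$, the set $C_i$ contains one of $(\rho,0)$ and $(\rho,1)$.

For $x\in D$ and $\alpha<\mathfrak c$ put
$$D(x,\alpha)=\{y\in D\setminus\{x\}:\Delta(x,y)=\alpha\},\qquad z_x(\alpha)=(c(\alpha),x(\alpha)).$$
Let $f_x:\beta D\setminus\{x\}\to C$ be the continuous map with constant value $z_x(\alpha)$ on each $D(x,\alpha)$. Its domain is compact. All closures below are taken in $\beta D$.

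For a free ultrafilter $u$, let $x_u\in D$ be its coordinatewise limit, and put $\ell(u)=f_{x_u}(u)$. Define
$$X_i=D\cup\{u\in\beta D\setminus D:\ell(u)\in C_i\}.$$
Clearly $X_0\cap X_1=D$.

For $x\in D$, consider the compact set of free ultrafilters
$$\Phi_x=\beta D\setminus\Big(\{x\}\cup\bigcup_{\alpha<\mathfrak c}\overline{D(x,\alpha)}\Big).$$

**Lemma 5.1.** *If $u\in\Phi_x$, then $\ell(u)=f_x(u)$.*

*Proof.* Let $\delta\le\mathfrak c$ be least such that $S=\bigcup_{\alpha<\delta}D(x,\alpha)\in u$. Since $u$ contains no $D(x,\alpha)$, the ordinal $\delta$ is a limit. For $\alpha<\delta$, minimality shows that $u$-almost every $y$ agrees with $x$ on $\alpha+1$. Hence $x_u\restriction\delta=x\restriction\delta$, and so $f_{x_u}$ and $f_x$ agree on $S$. ∎

### The Lindelöf property

Fix $i<2$ and a family $\mathcal U$ of open subsets of $\beta D$ covering $X_i$. Call a subset of $\beta D$ *small* if its intersection with $X_i$ is covered by countably many members of $\mathcal U$. Put
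$$E(x)=\{\alpha<\mathfrak c:\overline{D(x,\alpha)}\text{ is not small}\}.$$

**Lemma 5.2.** *Let $x\in D$.*

(a) *Each $z\in C_i$ has a neighbourhood containing $z_x(\alpha)$ for at most one $\alpha\in E(x)$.*

(b) *The set $\beta D\setminus\bigcup_{\alpha\in E(x)}\overline{D(x,\alpha)}$ is small.*

*Proof.* For $z\in C_i$, let $Y_z=\overline{D(x,\alpha)}$ if $z=z_x(\alpha)$, and let $Y_z=\emptyset$ if there is no such $\alpha$. This is well defined because $z_x$ is injective, and $Y_z$ is clopen.

By Lemma 5.1, the compact set $f_x^{-1}(z)\setminus Y_z=f_x^{-1}(z)\cap\Phi_x$ is contained in $X_i$. Since $f_x$ is a closed map, $z$ has an open neighbourhood $W_z$ in $C$ such that $f_x^{-1}[W_z]\setminus Y_z$ is covered by finitely many members of $\mathcal U$. This proves (a).

Countably many of the sets $W_z$ cover $C_i$. The complement of their union is a compact subset of $C_{1-i}$, hence countable. Also $f_x[X_i\cap\Phi_x]\subseteq C_i$ by Lemma 5.1. So countably many members of $\mathcal U$ cover $X_i\cap\Phi_x$ and all but countably many of the sets $\overline{D(x,\alpha)}$. The remaining sets with $\alpha\notin E(x)$ are small, as is $\{x\}$. This proves (b). ∎

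Call a node $s\in2^{<\mathfrak c}$ *large* if $\overline{\{y\in D:s\subseteq y\}}$ is not small. Call it *splitting* if both $s^\frown0$ and $s^\frown1$ are large. Write $|s|$ for its length. Suppose, towards a contradiction, that the empty node is large.

Every large $s$ has a splitting extension. Indeed, choose $x\in D$ extending $s$ recursively so that, for $\alpha\ge|s|$, the node $x\restriction(\alpha+1)$ is large whenever some immediate successor of $x\restriction\alpha$ is large. The cone above $s$ is disjoint from $D(x,\alpha)$ for $\alpha<|s|$. So by Lemma 5.2(b), some $\alpha\ge|s|$ belongs to $E(x)$. Then $x\restriction\alpha$ is splitting.

Call $A\subseteq2^\omega$ *abundant above* a large node $s$ if every large extension of $s$ has a splitting extension $t$ with $c(|t|)\in A$. We have just shown that $2^\omega$ is abundant above the empty node. Abundance passes to large extensions. If $A'\cup A''$ is abundant above $s$ and $A'$ is not, then $A''$ is abundant above any large node witnessing the failure for $A'$.

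We can therefore recursively choose large nodes $s_n$, splitting nodes $t_n$, and an increasing sequence of strings $v_n\in2^n$ such that:

* $\{\rho\in2^\omega:v_n\subseteq\rho\}$ is abundant above $s_n$;
* $s_n\subseteq t_n$ and $v_n\subseteq c(|t_n|)$;
* $t_n{}^\frown(n\bmod2)\subseteq s_{n+1}$.

Let $x\in D$ extend every $s_n$. Put $\rho=\bigcup_nv_n$ and $\alpha_n=|t_n|$. The $\alpha_n$ are distinct elements of $E(x)$, and
$$z_x(\alpha_{2n})\longrightarrow(\rho,0),\qquad z_x(\alpha_{2n+1})\longrightarrow(\rho,1).$$
One of these two limits belongs to $C_i$, contradicting Lemma 5.2(a). Hence $\beta D$ is small, and $X_i$ is Lindelöf. ∎

## 6. Proof of Theorem D

If the deciding system has more closure, the direction can be chosen countably complete. This gives a second covering theorem.

**Theorem 6.1.** *Assume CH and $\mathrm{GS}(\lambda)$ for all $\lambda$. Suppose there is a deciding system over a filter $F$ on $D$ whose poset $Q$ is $\omega_2$-closed. Let $O_0,O_1,O_2\subseteq\beta D$ be $G_\delta$-open. Then there is a $\sigma$-complete filter $\mathcal G\supseteq F$ such that $[\mathcal G]$ is contained in one of the $O_i$ or is disjoint from two of them.*

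*Proof.* Use Section 3 with $\Lambda=H_\theta$, so that $P=Q$. In $V[K]$, choose $H$ as in that section, so that $j''H$ is generated by a decreasing $\omega_1$-sequence in $N$. Since $j(Q)$ is $\omega_2$-closed in $N$, there is $m\in j(Q)$ below all of $j''H$.

By (J2), the family $\{j(A\cup A^\perp):A\in\mathcal A\}$ belongs to $N$ and has size at most $\aleph_1$ there. Its members are dense open subsets of $j(Q)\times j(Q)$. By $\omega_2$-closure, some $(m_0,m_1)\le(m,m)$ belongs to all of them. Put
$$w=\{A\in\mathcal A:(m_0,m_1)\in j(A)\}.$$
This is a direction at $H$. Its copy is definable in $N$ from $j''\mathcal A$, $j''Q$ and $(m_0,m_1)$, so $(H,w)$ is admissible. By (J3), $w$ is closed under countable intersections. By Lemma 3.2, both $\mathcal E^0$ and $\mathcal E^1$ are $\sigma$-complete in $N$.

If some $[\mathcal E^e]$ is disjoint in $N$ from two of the sets $j(O_i)$, the theorem follows by elementarity. Otherwise each $[\mathcal E^e]$ meets at least two of them, so there is a single $i<3$ such that $j(O_i)$ meets both. For $e<2$, choose a tower $T^e\in N$ with
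$$[T^e]\cap[\mathcal E^e]\ne\emptyset,\qquad[T^e]\subseteq j(O_i).$$
Take $p^*$ forcing all this, with this value of $i$, and let $\vec r$ be given by Lemma 3.4.

In $V$, let $g\in2^\omega$, and let $Y\subseteq H_\theta$ have size at most $\aleph_1$. By (J1), it is forced that $j(Y)\subseteq M^*$. Force below $p_g$ and use elementarity. We find that in $V$ there are a good $M\supseteq Y$ containing $\vec r$, and a tower $T$ surrounding $g$ over $(M,\vec r)$, with $[T]\subseteq O_i$.

Hence we can recursively satisfy the hypotheses of Lemma 3.1 with $\{g_\alpha:\alpha<\omega_1\}=2^\omega$ and $[T^\alpha]\subseteq O_i$ for every $\alpha$. The resulting filter satisfies $[\mathcal G]\subseteq O_i$. ∎

**Lemma 6.2.** *Let $\kappa<\mu$ be supercompact. Let $V_1=V[G]$ be generic for $\mathrm{Col}(\omega_1,{<}\kappa)$, and let $V_2=V_1[G']$ be generic for $\mathbb L=\mathrm{Col}(\kappa,{<}\mu)^{V_1}$. Then in $V_2$:*

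(a) *CH holds, $2^{\aleph_1}=\aleph_2=\kappa$, and $\aleph_3=\mu$;*

(b) *over every $\omega_3$-complete filter there is a deciding system with an $\omega_2$-closed poset;*

(c) *$\mathrm{GS}(\lambda)$ holds for every $\lambda$.*

*Proof.* Part (a) is standard. The other parts are the usual lifting arguments; see [5].

(b) Let $F\in V_2$ be a $\mu$-complete filter, and let $\lambda\ge|F|+\mu$. The cardinal $\mu$ is still supercompact in $V_1$. Take a $\lambda$-supercompactness embedding $i$ of $V_1$ with critical point $\mu$. The poset $Q=\mathrm{Col}(\kappa,[\mu,i(\mu)))$ is $\omega_2$-closed in $V_2$, and forcing with it lifts $i$ to $V_2$. In the target model, $i''F$ has size less than $i(\mu)$, so its intersection is nonempty. Define $F_q$ as in Lemma 2.3.

(c) Let $\lambda\ge\mu$, and let $j:V\to N$ be a $\lambda$-supercompactness embedding with critical point $\kappa$. Put $\mathbb C=\mathrm{Col}(\omega_1,[\kappa,j(\kappa)))$.

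We use the absorption theorem [5, §14]: if $\nu^{\aleph_0}=\nu$ and $\mathbb P$ is a separative $\sigma$-closed poset of size at most $\nu$, then $\mathbb P\times\mathrm{Col}(\omega_1,\nu)$ is forcing equivalent to $\mathrm{Col}(\omega_1,\nu)$. Applied in $N[G]$ with $\nu=\mu$, it shows that $\mathbb L\times\mathbb C$ is equivalent to $\mathbb C$.

Let $K_0$ be $\mathbb C$-generic over $V_2$. Then $N[G][G'][K_0]=N[\hat G]$ for some $\hat G\supseteq G$ that is $\mathrm{Col}(\omega_1,{<}j(\kappa))$-generic over $N$. So $j$ lifts to $j:V_1\to N[\hat G]$.

The set $j''G'$ belongs to $N[\hat G]$ and has size less than $j(\kappa)$ there. Its union is therefore a condition in $j(\mathbb L)$. Forcing below this condition lifts $j$ to $V_2$.

Every $\omega$-sequence of ordinals in $V_2[K_0]$ lies in $V$, hence in $N$. Thus $j(\mathbb L)$ is $\sigma$-closed in $V_2[K_0]$. The two-step forcing just described is therefore $\sigma$-closed in $V_2$, and it witnesses $\mathrm{GS}(\lambda)$. ∎

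To prove Theorem D, work in $V_2$. Let $X_0,X_1,X_2$ be Lindelöf, and suppose that some open cover of $D=X_0\times X_1\times X_2$ has no subcover of size at most $\aleph_2$. The complements of its members lie in an $\omega_3$-complete filter $F$, and no member of $[F]$ converges.

Apply Theorem 6.1 to the sets $O_i=O(\pi_i)$, obtaining $\mathcal G$. By Lemma 2.1, $[\mathcal G]$ is contained in none of them. It is therefore disjoint from two of them, and it contains an ultrafilter $u$ outside the third. Then $u\in[F]$ converges in all three coordinates, a contradiction. ∎
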